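\documentclass[12pt]{article}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opa}{\mathsf{a}}
\newcommand{\opb}{\mathsf{b}}
\newcommand{\opT}{\mathsf{T}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The sharp threshold for fixation of the\\ stochastic sandpile model on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the abelian stochastic sandpile on $\Z$ in which toppled particles jump left with probability $q\in(0,1)$. We show that a single density $\zeta_c(q)$ separates fixation from activity for all ergodic initial distributions that are not already stable. It equals the limiting density of the driven-dissipative model, which proves the density conjecture for this sandpile in dimension one. With $p=\min\{q,1-q\}$ we obtain $\frac{1+p}2\le\zeta_c(q)\le\frac{1+p}2+28p^2$, and in the symmetric case $0.795<\zeta_c\le0.995$. For $q\ne\frac12$ and i.i.d.\ initial conditions of finite variance, the system also stays active at the critical density.
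\end{abstract}

\section{Introduction}

This paper identifies the densities at which the stochastic sandpile model on $\Z$ fixates. In this abelian version of Manna's model~\cite{Manna}, a site with at least two particles ejects two of them, and each goes independently to the left with probability $q$ and to the right otherwise. For i.i.d.\ initial conditions, Podder and Rolla~\cite{PR} proved fixation at every density below $\frac12$, whatever the value of $q\in(0,1)$. We replace $\frac12$ by the optimal constant $\zeta_c(q)$, remove the independence assumption, and show that $\zeta_c(q)$ is the density selected by the driven-dissipative dynamics.

Earlier work is reviewed in \S\ref{background}, the results are stated in \S\ref{model}, and the method is outlined in \S\ref{method}. In \S\ref{sitewise} we recall the site-wise construction. In \S\ref{routes} we define the threshold as the growth rate of a last-passage problem and prove fixation below it. Activity above the threshold and the density conjecture are proved in \S\ref{above}, and the explicit bounds in \S\ref{bounds}. The critical point is treated in \S\ref{critical}.

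\subsection{Background}\label{background}

A sandpile can be run on an infinite lattice with a conserved density of particles, or in a finite box where particles are added one at a time and lost at the boundary. The first version has a transition between fixation and sustained activity. The \emph{density conjecture}, which goes back to the account of self-organized criticality in~\cite{DMVZ}, asserts that the second version settles at the density of that transition. It can fail for deterministic sandpiles~\cite{FLW}. For the stochastic sandpile it is recorded as a conjecture in~\cite{CF,CKSU}.

The rigorous results on the critical density of the stochastic sandpile on $\Z$ have been bounds. Rolla and Sidoravicius~\cite{RS} gave the lower bound $q(1-q)$, and the bound $\frac12$ of~\cite{PR} is the best that we know of. For $q=\frac12$, Hoffman, Hu, Richey and Rizzolo~\cite{HHRR} gave the upper bound $1-e^{-2\times10^5}$, while simulations suggest a value near $0.949$~\cite{sim}. In all dimensions the critical density is positive~\cite{ST} and less than one~\cite{CFT}. For the driven-dissipative model, Campailla and Forien~\cite{CF} found an exact sampling procedure, and Campailla, Kaiser, Sava-Huss and \"Uberbacher~\cite{CKSU} proved that the symmetric chain on an interval mixes in linear time.

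More is known for activated random walks. There the threshold is the same for all ergodic distributions of active particles~\cite{RSZ}. Hoffman, Johnson and Junge~\cite{HJJ} proved the density conjecture on $\Z$ by introducing \emph{layer percolation}, and Forien~\cite{Forien} gave another proof, which allows a bias. Building on~\cite{HJJ}, the papers~\cite{BHS,Expl} show that a single active particle can set off unending activity in a supercritical configuration. These arguments do not apply directly to the sandpile, where the ability of a site to hold a particle depends on the parity of all previous departures from it.

\subsection{Description of the model and results}\label{model}

Fix $q\in(0,1)$. A configuration is a function $\eta:\Z\to\{0,1,2,\dots\}$, and a site $x$ is \emph{unstable} if $\eta(x)\ge2$. An unstable site \emph{topples} at rate $1$: two of its particles jump, independently, to $x-1$ with probability $q$ and to $x+1$ with probability $1-q$. The system \emph{fixates} if every site topples finitely many times, and \emph{stays active} otherwise.

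\begin{theorem}\label{thm:main}
For every $q\in(0,1)$ there is a constant $\zeta_c=\zeta_c(q)$ with the following properties. Let the initial configuration $\eta$ be translation-invariant and ergodic, with $\zeta=\Ex\,\eta(0)<\infty$ and $\Prob[\eta(0)\ge2]>0$.
\begin{enumerate}[(a)]
\item If $\zeta<\zeta_c$, the system fixates almost surely.
\item If $\zeta>\zeta_c$, the system stays active almost surely.
\item If $\zeta=\zeta_c$, $q\neq\frac12$, and the $\eta(x)$ are i.i.d.\ with finite variance, the system stays active almost surely.
\end{enumerate}
\end{theorem}

The assumption $\Prob[\eta(0)\ge2]>0$ only excludes systems in which nothing ever moves.

The \emph{driven-dissipative chain} lives on $\{0,1\}^{\{1,\dots,n\}}$. At each step a particle is added at a uniformly chosen site, and unstable sites are toppled until none remain. Particles leaving $\{1,\dots,n\}$ are discarded. The full configuration can be reached from every state, so there is a unique stationary distribution $\pi_n$. Let $N_n$ be the number of particles in a sample from $\pi_n$.

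\begin{theorem}\label{thm:density}
For every $q\in(0,1)$ and $\eps>0$ there are $C,c>0$ such that, for all $n$,
\[
\Prob\big[\,|N_n-\zeta_c(q)\,n|>\eps n\,\big]\le Ce^{-cn}.
\]
\end{theorem}

\begin{theorem}\label{thm:bounds}
With $p=\min\{q,1-q\}$,
\[
\frac{1+p}{2}\le\zeta_c(q)\le\min\Big\{\frac{1+p}{2}+28p^2,\ 0.995\Big\}.
\]
Moreover, $\zeta_c(\frac12)\ge\frac{35}{44}>0.795$.
\end{theorem}

Thus the bound $\frac12$ of~\cite{PR} is not sharp for any $q$, although no larger constant works for all $q$ at once. We do not decide what happens at $\zeta=\zeta_c$ outside the hypotheses of Theorem~\ref{thm:main}(c). In particular, that question remains open for $q=\frac12$.

\subsection{About the proof method}\label{method}

The proofs in~\cite{RS,PR} settle particles one by one. We instead build a whole odometer from left to right, and ask how many particles per site it can leave behind. This is the viewpoint of~\cite{HJJ}. Our \emph{routes} are the sandpile counterpart of their infection paths. From them we also take the recentring at a reference odometer, the resulting superadditivity, and the plan of proving an exponential upper tail for the growth rate.

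Two things are needed to carry this out. The first is to restore translation invariance in the instruction stacks. We use the observation of~\cite{PR} that parities become almost uniform at heavily used sites, and show that routes which stay high behave as in a stationary model. The second is an upper tail bound valid for every bias. We obtain it by splicing all routes that start in a small box onto a single route. No result on activated random walks is used.

At the critical point we show that, under a bias, the largest possible odometer is not helped by its past excursions to low values. Wald's identity then forces it to come back down, and eventually no stable odometer is left.

\section{Site-wise representation}\label{sitewise}

By reflection we assume from now on that $q\ge\frac12$, and we write
\[
p=1-q,\qquad \mu=\frac pq\in(0,1],\qquad \kappa=\frac{q}{1+p}\in(0,1).
\]
Constants $C,c>0$ may change from line to line and may depend on $q$ and on parameters already fixed. Intervals are intervals of integers.

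Every site carries a stack of instructions, each of which is ``left'' with probability $q$ and ``right'' otherwise, independently of each other and of $\eta$. A toppling uses the next two instructions, and is \emph{legal} if the site is unstable. Let $L_x(k)$ and $R_x(k)$ count the left and right instructions among the first $2k$ at $x$. An \emph{odometer} is a function $u:\Z\to\{0,1,\dots\}$. We put
\[
\Phi_u\eta(x)=\eta(x)+R_{x-1}(u(x-1))+L_{x+1}(u(x+1))-2u(x),
\]
and call $u$ \emph{stable at $x$} if $\Phi_u\eta(x)\le1$. Negative values of $\Phi_u\eta$ are allowed.

We use the following facts from~\cite[Lemmas 1--4]{RS}. For finite $V$, all legal sequences of topplings in $V$ that stabilize $V$ have the same odometer $m_{V,\eta}$. It increases with $V$ to a limit $m_\eta$, possibly infinite. If $\eta$ is ergodic with finite density, then
\begin{equation}\label{zeroone}
\Prob[\text{the system fixates}]=\Prob[m_\eta(0)<\infty]\in\{0,1\}.
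\end{equation}
If $m_\eta$ is finite everywhere, then $\Phi_{m_\eta}\eta$ takes values in $\{0,1\}$. We also need the least action principle in the following form.

\begin{lemma}\label{least}
If $u$ is stable at every site of a finite set $V$, then $m_{V,\eta}\le u$.
\end{lemma}

\begin{proof}
Otherwise, take the first legal toppling that makes the count at some $x\in V$ exceed $u(x)$. Just before it, $x$ has toppled $u(x)$ times and each neighbour $y$ at most $u(y)$ times. So $x$ holds at most $\Phi_u\eta(x)\le1$ particles, a contradiction.
\end{proof}

The next lemma is the exact sampling theorem of~\cite{CF}. We include a proof, since we need it with a bias and will reuse the notation. Let $V=[1,n]$. Place one particle on each site of $V$, and let each independently, with probability $\frac12$, make one jump. Call the resulting configuration in $V$, after discarding particles outside, $\xi$. Then
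\begin{equation}\label{xi}
x-2\le\xi(1)+\dots+\xi(x)\le x+1\qquad(1\le x\le n).
\end{equation}

\begin{lemma}\label{exact}
For every fixed $\eta$, stabilizing $\eta+\xi$ in $V$ gives a sample from $\pi_n$.
\end{lemma}

\begin{proof}
Let $\opa_x$ be the Markov kernel on $\{0,1\}^V$ that adds a particle at $x$ and stabilizes, with $\opa_0=\opa_{n+1}$ the identity. Let $\opb_x=q\opa_{x-1}+p\opa_{x+1}$. Instructions left unused by a stabilization are again independent with the original law. Hence the abelian property shows that the $\opa_x$ commute, and that adding a configuration $\eta$ and stabilizing has kernel $\prod_x\opa_x^{\eta(x)}$. Toppling two added particles first gives the familiar relation $\opa_x^2=\opb_x^2$ (see~\cite{SD}).

For $S\subseteq V$ and $\omega\in(\Z/2\Z)^V$ vanishing off $S$, let $\opT^{S,\omega}$ be the product over $x\in S$ of $\opa_x$ if $\omega(x)=0$ and of $\opb_x$ if $\omega(x)=1$. Then $\opa_x\opT^{S,\omega}$ equals $\opb_x\opT^{S,\omega+\delta_x}$ for $x\in S$, and $\opT^{S\cup\{x\},\omega}$ for $x\in V\setminus S$. Iterating,
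\begin{equation}\label{walk}
\opa_x\opT^{S,\omega}=\Ex\,\opT^{S',\,\omega+v}.
\end{equation}
Here a walk with left probability $q$ runs from $x$ until it is outside $S$, the vector $v$ records the parities of its visits to the sites of $S$, and $S'$ is $S$ together with the final site if that site is in $V$.

So the average $\overline\opT$ of $\opT^{V,\omega}$ over uniform $\omega$ satisfies $\overline\opT\opa_x=\overline\opT$ for all $x$. Every row of $\overline\opT$ is therefore $\pi_n$. Finally, $\overline\opT$ is the kernel that adds $\xi$ and stabilizes.
\end{proof}

\section{Routes and strategy for stabilization}\label{routes}

\subsection{Staircases and routes}

For a non-decreasing $\varphi:\Z\to\Z$ and $\omega\in\Z/2\Z$, define the \emph{staircase}
\[
\Gamma(\varphi,\omega)=\{(\ell,r)\in\Z^2:\ \varphi(\ell)\le r\le\varphi(\ell+1),\ \ell+r+\omega\text{ even}\}.
\]
It consists of every second vertex of an up-right lattice path, so it is totally ordered. Its points with first coordinate $\ell$ form \emph{column} $\ell$. If column $\ell$ is empty, then $\varphi(\ell+1)=\varphi(\ell)$ and both $(\ell\pm1,\varphi(\ell))$ belong to the staircase.

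The staircase is \emph{standard} if $\varphi(0)=0$, the increments of $\varphi$ are independent and equal $i\ge0$ with probability $qp^i$, and $\omega$ is uniform and independent of $\varphi$. The increments then have mean $\mu$, and each column is empty with probability $q/2$.

Let $\varphi_x(\ell)$ be the number of right instructions before the $\ell$-th left instruction at $x$, with $\varphi_x(0)=0$. Its increments have the law just described, and we extend it to $\ell<0$ with independent ones. The possible outputs of site $x$ form the set
\[
\Gamma_x=\{(L_x(k),R_x(k)):k\ge0\}=\Gamma(\varphi_x,0)\cap\{\ell\ge0\}.
\]

Given sets $\Gamma_1,\Gamma_2,\ldots\subseteq\Z^2$ and a configuration $\eta$, a \emph{route} of length $n$ from the \emph{state} $(r_0,s_0)\in\Z^2$ is a sequence $(\ell_x,r_x)\in\Gamma_x$, $1\le x\le n$, whose \emph{fluxes} $s_x=\ell_x-r_{x-1}$ satisfy
\[
\sigma_x:=\eta(x)+s_{x+1}-s_x\le1\qquad(0\le x<n).
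\]
We call $\sigma_x$ the \emph{load} at $x$ and $(r_x,s_x)$ the state at $x$. The route is \emph{tight} if all its loads are $0$ or $1$. Its \emph{gain} after $x$ steps is
\[
g_x=\sigma_0+\dots+\sigma_{x-1}=s_x-s_0+H_x,\quad\text{where } H_x=\eta(0)+\dots+\eta(x-1).
\]
Routes starting at a site other than $0$ are defined by translation.

A route is \emph{real} if the $\Gamma_x$ come from the instruction stacks. For an odometer $u$, put $\ell_x=L_x(u(x))$ and $r_x=R_x(u(x))$. Then $s_x$ is the net flow from $x$ to $x-1$, and $\sigma_x=\Phi_u\eta(x)$. Real routes are thus stable odometers, and a finite $m_\eta$ gives tight ones.

A route is \emph{free} if $\eta\equiv0$ and the $\Gamma_x$ are independent standard staircases. We call such a sequence of staircases a \emph{free environment}.

\subsection{From real routes to free routes}

\begin{lemma}\label{recentre}
Let $\Gamma_x=\Gamma(\varphi_x,\omega_x)+(h_x,d_x)$, where the staircases $\Gamma(\varphi_x,\omega_x)$ are standard, the $h_x$ are deterministic integers, and the triples $(\varphi_x,\omega_x,d_x)$ are independent over $x$. Fix $\eta$ and $(r_0,s_0)$. There are translates $\Gamma'_x$ of the $\Gamma_x$ that form a free environment, such that for all $r,s$ the translations map the routes from $(r_0+r,s_0+s)$ bijectively onto the free routes from $(r,s)$, preserving loads.
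\end{lemma}

\begin{proof}
Put $r^\circ_0=r_0$, $\ell^\circ_x=r^\circ_{x-1}+s_0-H_x$ and $r^\circ_x=d_x+\varphi_x(\ell_x^\circ-h_x)$. Let $\Gamma'_x=\Gamma_x-(\ell_x^\circ,r_x^\circ)$. With $t=\ell^\circ_x-h_x$,
\[
\Gamma'_x=\Gamma\big(\varphi_x(t+\cdot)-\varphi_x(t),\ \omega_x+t+\varphi_x(t)\big).
\]
Since $t$ is determined by the sites before $x$, this staircase is standard and independent of those sites. The translations subtract $s_0-H_x$ from the flux $s_x$, which preserves the loads once $\eta$ is replaced by $0$.
\end{proof}

In particular, the law of the loads available in a free environment does not depend on the starting state. Real stacks are not standard, but they are nearly so in their high columns.

\begin{lemma}\label{transfer}
Fix $\eta$, a state $(r_0,s_0)$, and integer thresholds $h_x\ge0$ for $1\le x\le n$, where $n\le\infty$. The stacks can be coupled with a free environment so that, outside an event of probability at most $\sum_x\kappa^{h_x}$, the following hold for routes of length at most $n$.
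\begin{enumerate}[(i)]
\item Every real route from $(r_0,s_0)$ with $\ell_x\ge h_x$ for all $x$ has the same loads as some free route from $(0,0)$.
\item Every free route from $(0,0)$, with gains $g_x$, has a \emph{copy} $(\ell_x,r_x)_x$ with fluxes $\ell_x-r_{x-1}=s_0+g_x-H_x$, such that $(\ell_x,r_x)\in\Gamma_x$ whenever $\ell_x\ge h_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde\varphi_x=\varphi_x(h_x+\cdot)-\varphi_x(h_x)$ on the non-negative integers, extended to the negative ones by fresh increments. We have $\Ex(-1)^{\varphi_x(h)}=\kappa^h$, and $\varphi_x(h_x)$ is independent of $\tilde\varphi_x$. So there is a uniform bit $\tilde\omega_x$, independent of $\tilde\varphi_x$, that equals $h_x+\varphi_x(h_x)$ modulo $2$ except with probability at most $\kappa^{h_x}$. When it does, $\Gamma_x$ and $\Gamma(\tilde\varphi_x,\tilde\omega_x)+(h_x,\varphi_x(h_x))$ agree in all columns $\ell\ge h_x$. Do this independently at each site and apply Lemma~\ref{recentre} to the latter sets.
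\end{proof}

\subsection{Envelopes}

Given deterministic integers $y_0,e_1,e_2,\dots$, define the \emph{envelope} $y$ and its mean $\bar y$ by
\[
y_x=\varphi_x(y_{x-1}+e_x),\qquad \bar y_x=\mu(\bar y_{x-1}+e_x),\qquad \bar y_0=y_0 .
\]
Points of the staircase at $x$ satisfy $\varphi_x(\ell)\le r\le\varphi_x(\ell+1)$. By induction, a real or free route with $r_0\le y_0$ and $s_x+1\le e_x$ for all $x$ has $r_x\le y_x$. One with $r_0\ge y_0$ and $s_x\ge e_x$ for all $x$ has $r_x\ge y_x$. Let $W_n=1+\mu+\dots+\mu^{n-1}$.

\begin{lemma}\label{envelope}
For all $C_0,\delta>0$ there are $C,c>0$ such that, if $|y_0|\le C_0nW_n$ and $|e_x|\le C_0n$ for $x\le n$, then
\[
\Prob\Big[\max_{x\le n}|y_x-\bar y_x|>\delta nW_n\Big]\le Ce^{-cn}.
\]
\end{lemma}

\begin{proof}
Let $T$ be the first $x$ with $|y_x-\bar y_x|>\delta nW_n$. Put $z_x=y_{x-1}+e_x$, and let $\Delta_x$ be $\varphi_x(z_x)-\mu z_x$ if $x\le T$ and $0$ otherwise. For $x\le T\wedge n$ we have $|z_x|\le CnW_n$. Given the earlier sites, $\Delta_x$ is thus a sum of at most $CnW_n$ independent centred variables with exponential tails. Hence $Y_x=\sum_{i\le x}\mu^{x-i}\Delta_i$ satisfies $\Ex e^{tY_x}\le\exp(Ct^2nW_n^2)$ for $x\le n$ and small $|t|$. Taking $|t|$ to be a small multiple of $1/W_n$ gives $\Prob[|Y_x|>\delta nW_n]\le2e^{-cn}$. Since $Y_T=y_T-\bar y_T$, a union bound finishes the proof.
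\end{proof}

\subsection{The growth rate}

Let $G_n$ be the largest gain of a free route of length $n$ from $(0,0)$. From any state $(r,s)$, one of the columns $r+s$ and $r+s+1$ of the next staircase is non-empty. So every free route can be continued for ever with loads in $\{0,1\}$. In particular $G_0=0$ and $G_{n+1}-G_n\in\{0,1\}$. Define
\begin{equation}\label{rho}
\rho=\sup_{n\ge1}\frac{\Ex G_n}{n}.
\end{equation}
We shall prove the three theorems with $\zeta_c=\rho$.

\begin{lemma}\label{growth}
For every $\eps>0$ there is an infinite free route from $(0,0)$ whose gains satisfy $g_x\ge-C$ and $\Prob[g_x<(\rho-\eps)x]\le Ce^{-cx}$ for all $x$. Moreover, $G_n/n\to\rho$ in $L^1$.
\end{lemma}

\begin{proof}
Choose $k$ with $\Ex G_k>(\rho-\eps/2)k$. On successive blocks of $k$ sites, follow a route of maximal gain from the current state. By Lemma~\ref{recentre}, the gains of the blocks are independent copies of $G_k$. Since loads are at most $1$ and $G_k\ge0$, the gain over an initial part of a block is at least $-k$. Hoeffding's inequality gives the first assertion. It follows that $\Ex(\rho-G_n/n)_+\to0$, and $\Ex G_n\le\rho n$ then gives the second.
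\end{proof}

\subsection{Low density implies fixation}

When there is a bias, the left half-line can be handled by an explicit odometer.

\begin{lemma}\label{downstream}
Let $q>\frac12$, fix $\lambda\in(1,2]$ with $\lambda<q/p$, and put $\gamma=1-q/\lambda-p\lambda>0$. Let $k\ge1$ be an integer with $\eta(-x)\le\gamma k\lambda^x$ for all $x\ge1$, and put $u(-x)=\lceil k\lambda^x\rceil$ for $x\ge0$. With probability at least $1-Ce^{-ck}$, the odometer $u$ is stable at all negative sites and $R_{-1}(u(-1))\le L_0(k)$.
\end{lemma}

\begin{proof}
The mean of $\Phi_u\eta(-x)$ is at most $2-\gamma k\lambda^x$, and this variable involves $O(k\lambda^x)$ instructions. By Hoeffding's inequality, stability fails at $-x$ with probability at most $C\exp(-ck\lambda^x)$. Sum over $x$. The last assertion follows in the same way from $p\lambda<q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
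Condition on an $\eta$ whose averages on both half-lines converge to $\zeta<\rho$. Let $\eps=(\rho-\zeta)/3$, and consider the route of Lemma~\ref{growth}. Choose $x_0$ so large that, with probability at least $0.9$,
\[
-1+g_x-H_x\ge\eps x\qquad\text{for all }x\ge x_0,
\]
and that the thresholds $h_x=\lfloor\eps\max\{x,x_0\}\rfloor$ satisfy $\sum_x\kappa^{h_x}\le0.1$.

Take the copy of this route from the state $(a,-1)$ given by Lemma~\ref{transfer}. Its fluxes up to $x_0$ are at least $-K$, for a constant $K$ that does not depend on $a$. Define $z_1=a-K$ and $z_{x+1}=\varphi_x(z_x)-K$. Each $z_x$ tends to infinity with $a$, so for large $a$ we have $z_x\ge h_x$ for all $x\le x_0$ with probability at least $0.9$.

Suppose these two events hold and the coupling succeeds. By induction, $\ell_x\ge z_x\ge h_x$ and $(\ell_x,r_x)\in\Gamma_x$ for $x\le x_0$. For $x>x_0$ the induction continues, because $r_{x-1}\ge0$ gives $\ell_x\ge s_x\ge h_x$. Thus, for all large $a$, an infinite real route from $(a,-1)$ exists with probability at least $0.7$.

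Now set $u(0)=k$ and $a=R_0(k)$, which is independent of the stacks at positive sites. For large $k$, with probability at least $\frac23$, we can extend $u$ to the right so that it is stable at all positive sites and $L_1(u(1))\le R_0(k)-\eta(0)$. With probability at least $\frac23$, we can extend it to the left so that it is stable at all negative sites and $R_{-1}(u(-1))\le L_0(k)$. This follows by reflection if $q=\frac12$, and from Lemma~\ref{downstream} otherwise. When both extensions exist, $u$ is also stable at $0$, and Lemma~\ref{least} gives $m_\eta(0)\le k$. We conclude by~\eqref{zeroone}.
\end{proof}

\section{Activity and the stationary density}\label{above}

Let $F_n$ be the largest gain of a \emph{tight} free route of length $n$ from $(0,0)$. The results of this section rest on the following estimate, whose proof is postponed to \S\ref{tailproof}.

\begin{lemma}\label{tail}
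For every $\eps>0$, we have $\Prob[F_n>(\rho+\eps)n]\le Ce^{-cn}$.
\end{lemma}

\subsection{High density implies activity}

As in~\cite{BHS,Expl}, we show that a large enough avalanche is unlikely to stop.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Condition on an $\eta$ that has average $\zeta>\rho$ on the left half-line and infinitely many unstable sites on the right one. Put $\eps=(\zeta-\rho)/100$. Let $E_n$ be the event that there is a tight real route of length $k=\lfloor n/2\rfloor$, starting at site $-n$, with
\[
0\le r_0\le2\eps n,\qquad |s_0|\le2\eps n+1,\qquad \ell_x\ge\eps n/4\quad(1\le x\le k).
\]
We claim that $\Prob[E_n]\le Ce^{-cn}$.

There are $O(n^2)$ starting states. By Lemmas~\ref{transfer} and~\ref{tail}, outside an exponentially unlikely event, all these routes have $g_x\le\rho x+2\eps n$ for all $x\le k$. (For $x\le\eps n$ this is trivial.) For large $n$, the $x$ sites starting from $-n$ contain at least $\zeta x-\eps n$ particles, for every $x\le k$. Hence
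\[
s_x+1\le e_x:=\lfloor6\eps n-100\eps x\rfloor .
\]
Consider the envelope with these $e_x$ and $y_0=\lceil2\eps n\rceil$. The $e_x$ are non-increasing, while their weights $\mu^{k-x+1}$ in $\bar y_k$ are non-decreasing. Therefore, for large $n$,
\[
\bar y_k\le\mu W_k\Big(y_0+\frac1k\sum_{x=1}^ke_x\Big)\le-16\eps\mu\, nW_k .
\]
By Lemma~\ref{envelope}, $r_k\le y_k<0$ outside another exponentially unlikely event. This is impossible for a real route, and the claim follows.

Let $E'_n$ be the event that $L_{-y}(\lceil\eps n/2\rceil)<\eps n/4$ for some $y\in[n/2,n)$. It is exponentially unlikely too. So almost surely there is $n_0\ge2$ such that neither $E_n$ nor $E_n'$ occurs for any $n\ge n_0$.

Suppose that $m_\eta$ is finite and that $m_\eta(-y)\ge\eps y$ for $1\le y\le n_0$. Then
\begin{equation}\label{linear}
m_\eta(-y)\ge\eps y\qquad\text{for all }y\ge1 .
\end{equation}
Indeed, let $n$ be the first exception. The tight route given by $m_\eta$ from site $-n$ has $r_0,s_0\le2\eps n$ and $s_0\ge s_1-1\ge-r_0-1$. As $E_n'$ fails, this route realizes $E_n$, a contradiction.

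Stability at $-y$ implies $2m_\eta(-y)\ge L_{-y+1}(m_\eta(-y+1))-1$. So there is an integer $K$ such that $L_0(m_\eta(0))\ge K$ forces $m_\eta(-y)\ge\eps y$ for $1\le y\le n_0$. Both $n_0$ and $K$ depend only on the stacks at negative sites. Given those stacks, choose $D$ so that $[0,D]$ contains $K$ unstable sites. With positive probability, the first $2K$ instructions at every site of $[0,D]$ point left. We can then legally move $K$ pairs of particles to $-1$, one pair at a time.

Thus, with positive probability, either $m_\eta$ is infinite somewhere or~\eqref{linear} holds. If the system fixated, then by~\eqref{zeroone} $m_\eta$ would be an almost surely finite stationary sequence, and both alternatives would have probability zero.
\end{proof}

\subsection{The driven-dissipative model}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We condition on $\xi$ and take $n$ large.

\emph{Upper bound.} Let $\eta$ be $\xi$ plus $n$ particles at each site of $[1,n]$, and $0$ elsewhere. By Lemma~\ref{exact}, stabilizing it in $[1,n]$ leaves $N_n$ particles. The odometer gives a tight route of length $n$ from $(0,s)$, where $s\le n^2+n$ is the number of particles lost on the left. Its gain is at least $N_n-1$. Every site topples at least $\lfloor n/2\rfloor$ times, so all $\ell_x$ are at least $n/4$, except with exponentially small probability. Lemma~\ref{transfer} and a union bound over $s$ give, for every $t$,
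\begin{equation}\label{NF}
\Prob[N_n>t+1]\le(n^2+n+1)\,\Prob[F_n>t]+Ce^{-cn}.
\end{equation}
Now apply Lemma~\ref{tail}.

\emph{Lower bound.} Let $\eta=\xi$, so that $H_x\le x$ by~\eqref{xi}. All statements below hold outside exponentially unlikely events. The route of Lemma~\ref{growth} satisfies $g_x-H_x\ge-(1-\rho)x-3\eps n$ for all $x\le n+1$. Take its copy from a state $(0,\alpha)$, with thresholds $\lfloor\eps n\rfloor$. If the copy is a real route of length $n+1$, it gives an odometer that is stable on $[1,n]$. By Lemma~\ref{least}, at most $\ell_1\le\alpha+1$ particles are then lost on the left.

If $q>\frac12$, take $\alpha=\lceil(1-\rho)(n+1)+4\eps n\rceil$. Then, inductively, $\ell_x\ge s_x\ge\eps n$, so the copy is real. Lemma~\ref{downstream}, with the origin moved to $n+1$ and $k=\lfloor\eps n\rfloor$, and Lemma~\ref{least} show that at most $5\eps n$ particles are lost on the right.

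If $q=\frac12$, take $\alpha=\lceil(1-\rho)(n+1)/2+5\eps n\rceil$, so that
\[
s_x\ge e_x:=\big\lfloor(1-\rho)\big(\tfrac{n+1}2-x\big)+2\eps n\big\rfloor .
\]
For $x\le(n+1)/2$ we again have $\ell_x\ge s_x\ge\eps n$. The envelope with these $e_x$ and $y_0=0$ has $\bar y_x\ge(2\eps n-1)x$ for $x\le n$. By Lemma~\ref{envelope}, $y_x\ge\eps n^2/3$ for $n/3\le x\le n$. For $(n+1)/2<x\le n+1$ the induction therefore continues with $\ell_x\ge y_{x-1}+e_x\ge\eps n$, and the copy is real. By reflection, at most $\alpha+1$ particles are lost on the right as well.

Since $\xi$ has at least $n-2$ particles, in both cases $N_n\ge(\rho-11\eps)n$.
\end{proof}

\subsection{The upper tail}\label{tailproof}

We prove Lemma~\ref{tail}. Fix an integer $K\ge2$. For a large integer $t$, put $k=Kt$ and $w=\lceil tW_t\rceil$. Let $F_n^\square$ be the largest gain of a tight free route of length $n$ from any state in the box $\mathcal B=[0,w-1]\times[0,t-1]$.

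\emph{Step 1: a box is worth little more than a point.} We show that
\begin{equation}\label{box}
\Prob[F_k^\square>\rho k+5t]\to0\qquad\text{as }t\to\infty .
\end{equation}
Let $P$ be a tight route from $(0,4t)$, and let $Q$ be any tight route of length $k$ from $\mathcal B$. For $x\le t$ we have $s^P_x\ge4t$ and $s_x^Q+1\le2t$. So $r^P_t\ge y^-_t$ and $r_t^Q\le y_t^+$, where $y^-$ is the envelope with $y_0=0$, $e_x=4t$, and $y^+$ is the one with $y_0=w$, $e_x=2t$. Since
\[
\bar y^-_t-\bar y^+_t=2t\mu W_t-\mu^tw\ge\mu(tW_t-1),
\]
Lemma~\ref{envelope} gives $y_t^->y_t^+$ with probability tending to one. On this event, which does not depend on $Q$, we have $\ell^P_t\ge\ell^Q_t$.

Let $x\ge1$ be the first site with $\ell_x^P\ge\ell_x^Q$. Then $r^P_{x-1}\le r^Q_{x-1}$, by the ordering of the staircase if $x>1$ and by the choice of starting states if $x=1$. Follow $P$ up to $x-1$ and $Q$ from $x$ onwards. The new flux at $x$ is $\ell_x^Q-r^P_{x-1}$, which lies between $s^Q_x$ and $s_x^P$. Hence the loads at $x-1$ and $x$ are at most those of $P$ and $Q$ respectively, and we have a route from $(0,4t)$. Its final flux is at least $s_k^Q$, which is at least the gain of $Q$.

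So $F^\square_k$ exceeds the largest gain from $(0,4t)$ by at most $4t$. That gain has the law of $G_k$, and~\eqref{box} follows from Lemma~\ref{growth}.

\emph{Step 2: few boxes are reached.} A tight route of length $k$ from $\mathcal B$ ends with $0\le s_k<(K+1)t$ and $0\le r_k\le y_k$, where $y$ is the envelope with $y_0=w$ and $e_x=(K+1)t$. The final states are thus covered by $J=(K+1)(1+\lfloor y_k/w\rfloor)$ translates of $\mathcal B$. As $W_k\le KW_t$, we have $\Ex y_k=\bar y_k\le(K+1)^2w$, and so $\Ex J\le2(K+1)^3$.

The variable $(y_k-\bar y_k)/w$ is centred, is bounded below by $-(K+1)^2$, and tends to $0$ in probability by Lemma~\ref{envelope}. It therefore tends to $0$ in $L^1$. With~\eqref{box}, this gives $\Ex[J;\,F^\square_k>\rho k+5t]\to0$.

\emph{Step 3: iteration.} Choose $\Lambda>0$ with $2(K+1)^3e^{-\Lambda}\le\frac14$, and put
\[
Z_i=\exp\Big(\frac\Lambda t\big(F^\square_{ik}-i(\rho k+6t)\big)\Big).
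\]
Always $Z_1\le e^{\Lambda K}$, and $Z_1\le e^{-\Lambda}$ when $F^\square_k\le\rho k+5t$. By Step~2 we can fix $t$ so that $\Ex[JZ_1]\le\frac12$.

A tight route of length $(i+1)k$ from $\mathcal B$ gains at most $F_k^\square$ in its first $k$ steps, and then continues from one of the $J$ boxes. Given the first $k$ staircases, the best gain from each of these boxes has the law of $F^\square_{ik}$, by Lemma~\ref{recentre}. Bounding the maximum of the corresponding exponentials by their sum gives $\Ex Z_{i+1}\le\Ex[JZ_1]\,\Ex Z_i$. Hence
\[
\Prob[F_{ik}>(\rho+6/K)ik]\le\Ex Z_i\le2^{-i}.
\]
Since $F_n\le F_{ik}+k$ for $i=\lfloor n/k\rfloor$, and $K$ is arbitrary, Lemma~\ref{tail} follows.\qed

\section{Explicit bounds on the threshold}\label{bounds}

This section proves Theorem~\ref{thm:bounds}. All routes in it are free and start from $(0,0)$, so that $s_x=g_x$.

\subsection{Lower bounds}

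We have $G_1=1$ exactly when column $1$ is non-empty. So~\eqref{rho} gives $\rho\ge1-q/2=(1+p)/2$.

To do better, we keep all the points of a column. Suppose that we have routes with a common flux $s$ whose last $r$-values are $r,r+2,\dots,r+2i$. They can obtain load $1$ in the columns $r+s+1,r+s+3,\dots,r+s+1+2i$ of the next staircase. If one of these is non-empty, keep the first such column. Otherwise keep column $r+s$, with load $0$. The points of the kept column give the next family of routes.

Given that column $\ell$ is empty, column $\ell+2$ is empty exactly when the increment of $\varphi$ at $\ell+1$ is even and the one at $\ell+2$ is zero. This has probability $q/(1+p)=\kappa$, independently of the earlier columns. So the load is $0$ with probability $\frac q2\kappa^i$.

Read the staircase upwards from its first point in a column $\ell\ge r+s$. Successive points differ by independent steps $(2,0)$, $(1,1)$, $(0,2)$, with probabilities $q^2$, $2pq$, $p^2$. The choice of column is unaffected by the steps of the last kind. Hence the next value of $i$ is independent of the past, and equals $t$ with probability $(1-p^2)p^{2t}$. From the second step on, the load is therefore $0$ with probability
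\[
\frac q2\cdot\frac{1-p^2}{1-p^2\kappa}.
\]
For $q=\frac12$ this is $\frac9{44}$, so $\rho\ge\frac{35}{44}$.

\subsection{The upper bound for a strong bias}

We may assume $p\le\frac13$, as otherwise $28p^2>1$. Then $\mu\le\frac32p\le\frac12$. Let $D_x^i$ be the diameter of the set of values of $r_x$ over routes with $s_x\ge G_x-i$. Thus $D^i_0=0$.

Such a route has $s_{x-1}\ge G_{x-1}-i-1$ and $G_{x-1}-i\le s_x\le G_{x-1}+1$. So $\ell_x=r_{x-1}+s_x$ lies among $D^{i+1}_{x-1}+i+2$ consecutive columns determined by the earlier sites. Given those sites, $D^i_x$ has mean at most $\mu(D^{i+1}_{x-1}+i+2)$. Iterating,
\[
\Ex D^1_x\le\sum_{t\ge1}(t+2)\mu^t\le8\mu .
\]

If $D^1_{x-1}=0$, all routes with $s_x=G_x$ use the same column at $x$, which is one of two columns determined by the earlier sites. Then $D^0_x>0$ requires an increment of at least $2$ in one of these, which has probability at most $2p^2$. If $D^1_{x-1}\ge1$, the conditional probability that $D_x^0>0$ is at most $\mu(D^1_{x-1}+2)\le3\mu D_{x-1}^1$. Altogether,
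\[
\Prob[D^0_x>0]\le2p^2+24\mu^2\le56p^2 .
\]
When $D_x^0=0$, the event $G_{x+1}=G_x+1$ requires one specified column to be non-empty. Its probability is therefore at most $1-\frac q2+\frac q2\,\Prob[D_x^0>0]$. Averaging over $x$ and using Lemma~\ref{growth} gives $\rho\le\frac{1+p}2+28p^2$.

\subsection{The uniform upper bound}

Fix a sequence of loads in $\{0,1\}^n$, which determines all the fluxes. Let $Z_x$ now be the number of distinct values of $r_x$ over routes of length $x$ with these loads.

From one state, the next column is prescribed. The number $K$ of its points satisfies $\Ex K=(1+\mu)/2=1/(2q)$ and $\Prob[K\ge1]=1-q/2$. These points prescribe $K$ columns of the following staircase, spaced two apart, each with $1/(2q)$ points on average. If the column between two consecutive ones is empty, they share a value of $r$. The expected number of distinct values after two steps is thus at most
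\[
\frac1{4q^2}-\frac q2\,\Ex(K-1)_+=\frac1{4q^2}-\frac{p^2}4\le\frac{15}{16},
\]
the middle expression being decreasing in $q\in[\frac12,1)$. Hence $\Ex Z_{x+2}\le\frac{15}{16}\Ex Z_x$, and the chosen loads are realized with probability at most $(15/16)^{\lfloor n/2\rfloor}$.

The number of sequences with at most $0.005n$ zeros is at most $e^{0.0315n}$, because $-0.005\log0.005-0.995\log0.995<0.0315$. On the other hand, $\frac12\log\frac{16}{15}>0.0322$. So $\Prob[F_n>0.995n]\le Ce^{-cn}$. By~\eqref{NF} and Theorem~\ref{thm:density}, $\rho\le0.995$. This completes the proof of Theorem~\ref{thm:bounds}.

\section{Activity at the critical density}\label{critical}

Assume now that $q>\frac12$, so $\mu<1$, and that $\eta$ is i.i.d.\ with mean $\rho$, finite variance, and $\Prob[\eta(0)\ge2]>0$. Since $\rho\le1$, the variance is positive.

For an integer $M\ge0$, let $U_x$ be the maximum of $\ell_x+r_x$ over real routes of length $x$ from $(0,M)$, or $-\infty$ if there are none. It is determined by $\eta(0),\dots,\eta(x-1)$ and the stacks at $1,\dots,x$. Stopping times in the next lemma refer to this information.

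\begin{lemma}\label{descent}
For every large $M$ there is a bounded stopping time $S\ge1$ such that $\Prob[U_S\le M^{1/4}]\ge\frac34$ and $\Prob[U_S>M^4]\le1/M$.
\end{lemma}

We first deduce the theorem. The lemma is then proved in \S\ref{forget} and \S\ref{descentproof}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Let $\theta(M)$ be the probability that $U_x>-\infty$ for all $x$, and put $\theta(-\infty)=0$. It increases with $M$ to a limit $\theta^*$.

The points of a real route after site $x$ also form a route started at $x$ from the state $(0,\ell_x+r_x)$. Indeed, $r_x\ge0$ and $s_x\le\ell_x$, so this change increases no load. The same observation shows that a finite $m_\eta$ gives an infinite route from $(0,M)$ for some $M$. It is thus enough to prove $\theta^*=0$. It also shows that $\theta(M)\le\Ex\,\theta(U_S)$ for bounded stopping times $S\ge1$.

Put $M_i=2^{4^i}$ and $d_i=\theta^*-\theta(M_i)$, which decreases to $0$. For large $i$, Lemma~\ref{descent} gives $d_i\ge\frac34d_{i-1}+(\frac14-\frac1{M_i})d_{i+1}$, that is,
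\[
3(d_{i-1}-d_i)\le d_i-d_{i+1}+4d_{i+1}/M_i .
\]
Summing over $i>I$, for $I$ large, gives $3d_I\le2d_I$. So $\theta(M)=\theta^*$ for $M=M_I$.

With some probability $c>0$, we have $\eta(0),\dots,\eta(M)\ge2$ and the first $M$ instructions at each of the sites $1,\dots,M$ point left. A route from $(0,M)$ then has $s_x\le M-x$, and inductively $\ell_x=s_x$ and $r_x=0$ for $x\le M$. It would need $\ell_{M+1}<0$, so $U_{M+1}=-\infty$. Hence $\theta^*=\theta(M)\le(1-c)\theta^*$, and $\theta^*=0$.
\end{proof}

\subsection{Forgetting the left boundary}\label{forget}

Fix a configuration $\eta$ on $V=[1,j]$. Let $\beta(a,b)$ be the number of particles lost on the right when $\eta+a\delta_1+b\delta_j$ is stabilized in $V$.

\begin{lemma}\label{local}
For even $j$ and all $\eta$, $a$, $b$,
\[
\Prob[\beta(a+1,b)\ne\beta(a,b)]\le\mu^j+C2^je^{-cb},
\]
where $C$ and $c$ depend only on $q$.
\end{lemma}

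\begin{proof}
We first show that each row of $\opa_j^b$ is within $C2^je^{-cb}$ of $\pi_j$ in total variation. The idea of filling the interval and then mixing the parities is used in~\cite{CKSU} for symmetric jumps and uniform driving.

By~\eqref{walk}, $\opa^b_j=\Ex\,\opT^{S,\omega}$, where $(S,\omega)$ is produced from $(\emptyset,0)$ by $b$ independent walks from $j$. Each walk would reach $0$ before $j+1$ with probability at least $1-\mu$, in which case it enlarges $S$ unless $S=V$. So $S=V$ after half of the walks, except with probability $C2^je^{-cb}$. The remaining walks add independent parity vectors to $\omega$.

For non-empty $A\subseteq V$, let $f(z)$ be the mean of $(-1)^{\#\{\text{visits to }A\}}$ for a walk from $z$ killed on leaving $V$. We claim that $|f(j)|\le1-c$. If $A\neq V$, choose $y,y+1\in V$ with exactly one of them in $A$. A walk from $y+1$ begins by stepping to $y$ and back with probability $pq$, and this reverses the sign. So $(1+pq)|f(y+1)|\le1-pq$. The walk from $j$ visits $y+1$ with probability at least $1-\mu$, which gives the claim. If $A=V$, the sign is $-1$ for an exit on the right and, as $j$ is even, $+1$ for an exit on the left. These have probabilities at least $p$ and $1-\mu$, and the claim follows again.

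By Fourier inversion on $(\Z/2\Z)^V$, the final $\omega$ is within $C2^je^{-cb}$ of uniform. Since the rows of $\overline\opT$ equal $\pi_j$, this proves the first assertion.

It remains to add a particle at $1$ to a sample from $\pi_j$. Let $\psi(x)$ be the probability that a walk from $x$ hits $j+1$ before $0$. The sum of $\psi$ over all particles, including the lost ones, is a bounded martingale during the stabilization. The configuration in $V$ has law $\pi_j$ both before the addition and at the end. So the mean number of particles lost on the right is $\psi(1)\le\mu^j$.
\end{proof}

\subsection{Descent of the highest route}\label{descentproof}

We prove Lemma~\ref{descent}. Put $n=M^3$ and $j=2\lfloor M^{1/20}\rfloor$, and fix $\mu'\in(\mu,1)$. Let $S$ be the first $x\ge1$ with $U_x\le M^{1/4}$, or $2n$ if that is smaller. Real routes start from $(0,M)$ and have length at most $2n$. Call one \emph{high} if $\ell_x\ge j$ for all $x$. Let $\mathcal G$ be the event that the following hold.
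\begin{enumerate}[(G1)]
\item We have $r\le\mu'\ell+j$ for all $(\ell,r)\in\Gamma_x$ and all $1\le x\le2n$.
\item On every interval of $j$ sites in $[1,2n]$, we have $\beta(a,b)=\beta(0,b)$ for all $0\le a\le M^4$ and $j^2\le b\le M^4$.
\item The coupling of Lemma~\ref{transfer}, constructed given $\eta$ from the state $(0,M)$ with thresholds $j$ on $[1,2n]$, succeeds.
\end{enumerate}
The walk $\varphi_x(\ell+1)-\mu'\ell$ has negative drift, so its maximum has an exponential tail. With Lemmas~\ref{local} and~\ref{transfer}, this gives $\Prob[\mathcal G^c]\le M^Ce^{-cj}\le1/M$ for large $M$.

On $\mathcal G$, every real route has $\ell_x=r_{x-1}+s_x\le\mu'\ell_{x-1}+j+M+2n$, where we set $\ell_0=0$. Hence $\ell_x+r_x\le Cn\le M^4$, which proves the second assertion of the lemma.

\emph{Step 1: on $\mathcal G$, if $U_x>M^{1/4}$ for all $x\le2n$, then each $U_y$, $y\le 2n$, is attained by a high route.} First, every real route satisfies
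\begin{equation}\label{back}
\ell_z\ge(1-\mu')\ell_y-j-(y-z)\qquad(1\le z\le y).
\end{equation}
To see this, let $z'$ maximize $\ell$ on $[z,y]$. If $z'=z$ there is nothing to prove. Otherwise (G1) gives $s_{z'}\ge(1-\mu')\ell_{z'}-j$. Fluxes increase by at most $1$ per step, so $\ell_z\ge s_z\ge s_{z'}-(y-z)$, and~\eqref{back} follows.

By (G1) and~\eqref{back}, any route attaining $U_y>M^{1/4}$ has $\ell_z\ge j^2$ for all $z\in[1,y]$ with $z\ge y-j-1$. This proves the claim for $y\le j+2$.

For larger $y$ we use induction. Let $Q$ attain $U_y$, and let $P$ be a high route attaining $U_{y-1}$. Put
\[
I=[y-j-1,y-2],\qquad a=r^P_{y-j-2},\qquad a'=r^Q_{y-j-2},\qquad b=\ell^Q_{y-1}.
\]
Then $j^2\le b\le\ell^P_{y-1}$. Let $D$ be the odometer that legally stabilizes $\eta$ in $I$, with $a$ particles added at the left end and $b$ at the right end. By Lemma~\ref{least}, $D$ is at most the odometer of $P$ on $I$. By (G2) and Lemma~\ref{least} applied to $Q$, the number of particles that $D$ sends to $y-1$ is
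\[
\beta(a,b)=\beta(a',b)\le r^Q_{y-2}.
\]
Now follow $P$ before $I$, then $D$ on $I$, and then $Q$ at $y-1$ and $y$. The loads in $I$ are $0$ or $1$. The load at $y-j-2$ is at most that of $P$, and the load at $y-1$ is at most that of $Q$. So this is a real route attaining $U_y$. It is high on its last $j+2$ sites by the previous paragraph, and it agrees with $P$ elsewhere.

\emph{Step 2: the fluxes of high routes become negative.} Let $G_x$ refer to the free environment in (G3). The conditional law of this environment given $\eta$ does not depend on $\eta$, so the two are independent. On $\mathcal G$, every high route has
\[
s_x\le X_x:=M+G_x-H_x .
\]
Let $\tau$ be the first $x$ with $X_x\le-j$. We show that $\Prob[\tau\le n]\to1$ as $M\to\infty$.

The variable $T=\tau\wedge n$ is a stopping time for the i.i.d.\ pairs formed by $\eta(x-1)$ and the $x$-th free staircase. At time $T$, choose an optimal free route, recentre the later staircases at its final state by Lemma~\ref{recentre}, and start again. This produces independent copies of $(T,G_T)$. Concatenating the chosen routes shows that $G_N$ is at least the total gain of the cycles completed by time $N$. By the law of large numbers and Lemma~\ref{growth}, $\Ex G_T\le\rho\,\Ex T$. Wald's identity gives $\Ex H_T=\rho\,\Ex T$, and so $\Ex X_T\le M$.

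Also $X_T\ge-j-\max_{0\le x<n}\eta(x)$, and this maximum has mean $o(\sqrt n)$ because the variance is finite. Hence $\Ex(X_T)_+=o(\sqrt n)$. For every $\delta>0$,
\[
\Prob[\tau>n]\le\Prob[X_T>\delta\sqrt n]+\Prob[-j<X_n\le\delta\sqrt n]\le o(1)+C\delta .
\]
The first term is bounded by Markov's inequality, and the second by conditioning on $G_n$ and applying the central limit theorem to $H_n$. Since $\delta$ is arbitrary, $\Prob[\tau\le n]\to1$.

\emph{Step 3: conclusion.} Suppose that $\mathcal G$ holds, that $\tau\le n$, and that $U_x>M^{1/4}$ for all $x\le2n$. By Step~1, some high route attains $U_{\tau+j}$. By Step~2, its fluxes are non-positive on $[\tau,\tau+j]$. So $\ell_x\le r_{x-1}\le\mu'\ell_{x-1}+j$ for $\tau<x\le\tau+j$, and
\[
\ell_{\tau+j}\le(\mu')^jM^4+\frac j{1-\mu'}\le Cj .
\]
By (G1), $U_{\tau+j}\le Cj<M^{1/4}$ for large $M$, a contradiction. Thus $U_S\le M^{1/4}$ on $\mathcal G\cap\{\tau\le n\}$. The probability of this event tends to one, which proves Lemma~\ref{descent}.\qed

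\end{document}
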